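\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\dv}{\operatorname{div}}

\begin{document}

\title{Turning point principle for linear and nonlinear stability\\ of gaseous stars with general equations of state}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study non-rotating stars of the 3D Euler-Poisson system. For every barotropic equation of state and every compactly supported star, we show that the number of unstable modes is a winding number of the mass-radius curve. This removes from the turning point principle of Lin and Zeng both the assumption on the pressure near the vacuum and the restriction to the first branch of stars. Under mild structure conditions on the pressure, the same curve is shown to govern nonlinear stability. This holds without symmetry for all finite energy dissipative solutions, whose existence is also proved. The turning points themselves are included: a star of extremal mass is nonlinearly unstable even when it is spectrally stable. For analytic pressure laws we obtain a necessary and sufficient condition for nonlinear stability.
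\end{abstract}

\section{Introduction}

A barotropic gas moving under its own gravity obeys the Euler-Poisson system
\begin{gather}
\rho_t+\nabla\cdot j=0,\label{EP1}\\
j_t+\nabla\cdot\Big(\frac{j\otimes j}{\rho}\Big)+\nabla P(\rho)=-\rho\nabla V,\qquad V=V[\rho]=-|x|^{-1}*\rho,\label{EP2}
\end{gather}
for the density $\rho\ge0$ and the momentum $j=\rho u$ on $\R^3$. We normalize $P(0)=0$ and assume
\begin{equation}\label{P1}
P\in C^1(0,\infty),\qquad P'>0,\qquad h(\rho):=\int_0^\rho\frac{P'(s)}{s}\,ds<\infty .
\end{equation}
The last condition is necessary for a static star to have a vacuum boundary, because $h(\rho)+V$ is constant inside such a star. Put $\Phi(\rho)=\int_0^\rho h$, and let $F=h^{-1}$, extended by zero to $(-\infty,0]$.

The radial equilibrium with center density $\mu>0$ is $\rho_\mu=F(y_\mu(|x|))$, where $(y_\mu,m_\mu)$ solves
\begin{equation}\label{ode}
y'=-\frac{m}{r^2},\qquad m'=4\pi r^2F(y),\qquad y(0)=h(\mu),\quad m(0)=0 .
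\end{equation}
Let $R(\mu)\in(0,\infty]$ be the radius at which $y_\mu$ vanishes, and let $\I=\{\mu:R(\mu)<\infty\}$. For $\mu\in\I$ we call $\rho_\mu$ a non-rotating star. We write $M(\mu)$ for its mass, $n^u(\mu)$ for its number of unstable modes (see Section \ref{s:lin}), and
\[
\Gamma(\mu)=(R(\mu),M(\mu)),\qquad \kappa(\mu)=M(\mu)/R(\mu).
\]
The set $\I$ need not be an interval, so the mass-radius curve $\Gamma$ may have several branches.

Lin and Zeng \cite{LZ} proved the turning point principle (TPP) under the additional assumption
\begin{equation}\label{LZhyp}
\lim_{s\to0+}s^{1-\gamma_0}P'(s)=K>0\quad\text{for some }\gamma_0\in(6/5,2).
\end{equation}
In that case $\I$ has a first component $(0,\mu_{\max})$. On it, $n^u$ changes only at extrema of $M$, going up by one at a counterclockwise turn of $\Gamma$ and down by one at a clockwise turn. The starting value comes from a comparison with Lane-Emden stars: it is $1$ if $\gamma_0<4/3$ and $0$ if $\gamma_0>4/3$.

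Our first result needs neither \eqref{LZhyp} nor a starting value, and it applies on every branch. For $\mu\in\I$ and $0<\nu<\mu$, consider the direction of the chord
\[
\mathbf e_\mu(\nu)=\frac{\Gamma(\mu)-\Gamma(\nu)}{|\Gamma(\mu)-\Gamma(\nu)|}\quad\text{if }\nu\in\I,\qquad\qquad \mathbf e_\mu(\nu)=(-1,0)\quad\text{if }\nu\notin\I .
\]

\begin{theorem}\label{T1}
Assume \eqref{P1}. Then $\I$ is open, and $\Gamma$ is injective and $C^1$ on $\I$ with $\Gamma'\neq0$. For each $\mu\in\I$, the map $\mathbf e_\mu$ is continuous on $(0,\mu)$ and has a unique continuous polar angle that lies in $(0,2\pi)$ for all small $\nu$. Let $\theta(\mu)$ be the limit of this angle as $\nu\uparrow\mu$. Then $\theta$ is a positive, continuous polar angle of the tangent $\Gamma'$, and
\begin{equation}\label{count}
n^u(\mu)=\Big\lceil\frac{\theta(\mu)}{\pi}\Big\rceil-1\qquad\text{for every }\mu\in\I .
\end{equation}
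\end{theorem}

So a star is spectrally stable if and only if $\theta(\mu)\le\pi$. Since $\theta\in\pi\mathbb Z$ exactly when $M'=0$, formula \eqref{count} contains the rule of \cite{LZ} for the jumps of $n^u$. It also covers $\gamma_0\le6/5$, $\gamma_0\ge2$, pressures with no power law at the vacuum, the starting value for $\gamma_0=4/3$, and the branches beyond $\mu_{\max}$.

We next turn to the nonlinear problem. Here we assume in addition that $P\in C^2(0,\infty)$ and that, for some $C,c>0$ and $\gamma>6/5$,
\begin{equation}\label{P2}
\rho|P''(\rho)|\le CP'(\rho)\ \ (\rho>0),\qquad h(\rho)\le CP'(\rho)\ \ (\rho\le1),\qquad P(\rho)\ge c\rho^{\gamma}\ \ (\rho\ge1).
\end{equation}
This allows all polytropes with exponent above $6/5$, the white dwarf law, and any exponent $\gamma_0>1$ at the vacuum. The last condition makes the gravitational energy finite.

A state $(\rho,j)$ has \emph{finite energy} if $\rho$, $\Phi(\rho)$ and $|j|^2/\rho$ are integrable. For such states set
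\begin{gather*}
E(\rho,j)=\int\Big(\frac{|j|^2}{2\rho}+\Phi(\rho)\Big)dx-\frac12\|\rho\|_*^2,\qquad \|\sigma\|_*^2=\frac1{4\pi}\int|\nabla V[\sigma]|^2dx,\\
d_\mu(\rho,j)=\int\Big(\frac{|j|^2}{2\rho}+\Phi(\rho)-\Phi(\rho_\mu)-y_\mu(\rho-\rho_\mu)\Big)dx .
\end{gather*}
The norm $\|\cdot\|_*$ is a multiple of the $\dot H^{-1}$ norm. The integrand of $d_\mu$ is nonnegative, since $y_\mu=\Phi'(\rho_\mu)$ inside the star and $y_\mu<0$ outside. When $d_\mu$ is small it controls $\|\rho-\rho_\mu\|_*^2$ (Lemma \ref{L:coer}). We read $\rho\nabla V$ as $\nabla\cdot\mathbb T(V)$, where $4\pi\mathbb T(V)=\nabla V\otimes\nabla V-\frac12|\nabla V|^2\,\mathrm{Id}$.

\begin{definition}
A \emph{dissipative solution} on $[0,T]$ or $[0,\infty)$ is a family of finite energy states $(\rho(t),j(t))$ with the following properties.

(a) It is continuous in $t$ in the sense of distributions. Its mass, kinetic energy and internal energy are bounded on bounded time intervals.

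(b) Equation \eqref{EP1} holds in distributions, and so does \eqref{EP2} with an extra term $\nabla\cdot\mathfrak R$ on the left. Here $\mathfrak R(t)$ is a weak-$*$ measurable family of matrix valued measures such that
\[
E(\rho(t),j(t))+c_0|\mathfrak R(t)|(\R^3)\le E(\rho(0),j(0))\quad\text{for a.e. }t .
\]
\end{definition}

The constant $c_0>0$ is fixed, and small enough for the existence result, Proposition \ref{P:exist}. Weak solutions satisfying the energy inequality are the case $\mathfrak R=0$. Hence the estimates below apply to them, and to classical solutions, for as long as they exist.

\begin{definition}
The star $\rho_\mu$ is \emph{stable} if for each $\epsilon>0$ there is $\delta>0$ with the following property. All data with $d_\mu<\delta$ have a global dissipative solution, and every dissipative solution with such data satisfies
\[
d^{\rm orb}(t):=\inf_{z\in\R^3}d_\mu\big(\rho(t,\cdot+z),j(t,\cdot+z)\big)<\epsilon\quad\text{for all }t .
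\]
The star is \emph{unstable} if there are $\epsilon_0>0$, a bounded vector field $\xi$ and times $T_\delta<\infty$ such that, for all small $\delta>0$, every dissipative solution on $[0,T_\delta]$ with data $(\rho_\mu,\delta\rho_\mu\xi)$ satisfies
\[
\max_{0\le t\le T_\delta}\ \inf_{z\in\R^3}\|\rho(t,\cdot+z)-\rho_\mu\|_*\ge\epsilon_0 .
\]
\end{definition}

By Proposition \ref{P:exist}, these data have a solution which is either global or lives until it reaches the distance $\epsilon_0$. So an unstable star always has escaping solutions, and it is not stable.

\begin{theorem}\label{T2}
Assume \eqref{P1} and \eqref{P2}, and let $\mu\in\I$.

(i) If $\theta(\mu)<\pi$, then $\rho_\mu$ is stable, and $d^{\rm orb}(t)\le Cd_\mu(\rho(0),j(0))$.

(ii) If $\theta(\mu)>\pi$, then $\rho_\mu$ is unstable with $T_\delta=\lambda^{-1}\log(1/\delta)+O(1)$, where $\lambda$ is the largest linear growth rate.

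(iii) Let $\theta(\mu)=\pi$, and put $W(\nu)=\int_\mu^\nu(M(s)-M(\mu))\kappa'(s)\,ds$.
\begin{itemize}
\item[(a)] If $W$ takes positive values arbitrarily close to $\mu$ on each side of $\mu$, then $\rho_\mu$ is stable.
\item[(b)] If $(\nu-\mu)(M(\nu)-M(\mu))\le0$ for all $\nu$ in a one-sided neighborhood $J$ of $\mu$, then $\rho_\mu$ is unstable with $T_\delta\le C\int_J(\delta^2+|W(\nu)|)^{-1/2}d\nu$.
\end{itemize}
\end{theorem}

\begin{corollary}\label{C1}
Assume \eqref{P1} and \eqref{P2}, and let $\mu\in\I$.

(i) If $M$ has a local maximum or minimum at $\mu$, strict or not, then $\rho_\mu$ is unstable.

(ii) Let $P$ be real analytic near $\rho=\mu$. Then $\rho_\mu$ is stable if $\theta(\nu)<\pi$ for all $\nu\ne\mu$ close to $\mu$, and it is unstable otherwise.
\end{corollary}

One case is not decided by Theorem \ref{T2}. It requires that $\theta(\mu)=\pi$ and that, on one side of $\mu$, $M-M(\mu)$ changes sign infinitely often while $W\le0$. This cannot happen for analytic $P$, and we leave it open. Oscillating potentials of this kind are also where the converse of the Lagrange-Dirichlet theorem fails in finite dimensions \cite{Laloy}.

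We now compare with earlier work. Versions of TPP are known for relativistic stars \cite{HL}, viscous stars \cite{CLW}, liquid Lane-Emden stars \cite{Lam} and some non-isentropic families \cite{LWZ2}. Conditional nonlinear stability of energy minimizers goes back to \cite{Rein,LS}. Lin, Wang and Zhu \cite{LWZ} proved nonlinear stability when $n^u=0$ and $M'\neq0$. For general perturbations they need only $P\in C^1$, with exponents in $(6/5,2)$ at $0$ and $\infty$, but they assume that a global weak solution exists and that its distance to the star is continuous in time. For radial perturbations their result is unconditional, under hypotheses that imply \eqref{P2}.

For polytropes, nonlinear instability was proved in \cite{Jang} for $6/5<\gamma<4/3$ and in \cite{DLYY} for $\gamma=4/3$; see also \cite{CCL}. For general pressures satisfying \eqref{LZhyp}, Lin and Wu \cite{LWu} recently proved radial instability when $n^u>0$ and $M'\ne0$, conditional on the existence of a regular solution up to the escape time. Related results for Euler-Riesz systems are in \cite{CCCY}. Theorem \ref{T2} assumes no symmetry, regularity or existence of the solution, and it allows $M'(\mu)=0$. The price is that our existence statement is for dissipative solutions rather than distributional ones. We know of no earlier nonlinear result at a turning point of the inviscid problem other than for the scale invariant polytrope $\gamma=4/3$.

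The proofs go as follows. Counting unstable modes by the nodes of a zero frequency solution is classical \cite{BTM}, and it expresses $n^u$ through a Pr\"ufer angle. To read this angle off $\Gamma$, we cut all stars at the level $y=s$ and deform $s$ from $0$ to nearly $h(\mu)$. The chords never vanish during this deformation, by uniqueness for \eqref{ode}.

For Theorem \ref{T2}, we test the momentum equation with a Lipschitz eigenfunction. In conservation form, the whole nonlinear remainder is then bounded by the relative energy. The energy inequality bounds the relative energy by finitely many mode amplitudes. Thus every dissipative solution obeys a closed finite system of differential inequalities, and no higher norms are needed.

Several ingredients come from elsewhere. The use of the Legendre transform for coercivity is from \cite{LWZ}. Controlling the stable directions by the energy is familiar from \cite{NS} and is used in \cite{LWu}, and the bootstrap for (ii) is that of \cite{GS}. Modulating along the family at a degenerate point follows the theory of standing waves \cite{CP,Ohta,Maeda}. The notion of solution, and the convexity condition behind \eqref{P2}, are adapted from \cite{AFN}; see \cite{CDGS} for measure-valued solutions of Euler-Poisson systems.

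Section 2 contains the linear theory and the proof of Theorem \ref{T1}. Section 3 proves Theorem \ref{T2} and Corollary \ref{C1}, and ends with examples. Dissipative solutions are constructed in the appendix.

\section{Linear stability of non-rotating stars}

In this section only \eqref{P1} is assumed.

\subsection{The family of steady states}

While $y>0$, problem \eqref{ode} is equivalent to
\begin{equation}\label{volterra}
y(r)=h(\mu)-4\pi\int_0^rs\Big(1-\frac sr\Big)F(y(s))\,ds,
\end{equation}
so its solution is unique and $C^1$ in $\mu$. The function $y_\mu$ is strictly decreasing and $m_\mu/r^3$ is nonincreasing. Hence
\begin{equation}\label{concave}
y_\mu(r_1)-y_\mu(r)\ge\frac{m_\mu(r)}{2r^3}(r^2-r_1^2),\qquad0\le r_1<r .
\end{equation}
If $R(\mu)=\infty$, then $y_\mu(r)\to0$ as $r\to\infty$. Otherwise $m_\mu\ge cr^3$ would drive $y_\mu$ to $-\infty$.

The function $F$ need not be Lipschitz at $0$. To cross the surface, we take $y$ as the independent variable:
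\begin{equation}\label{yode}
\frac{dr}{dy}=-\frac{r^2}{m},\qquad\frac{dm}{dy}=-\frac{4\pi r^4F(y)}{m}.
\end{equation}
The right sides are continuous in $y$ and analytic in $(r,m)$ for $m>0$. It follows that $\I$ is open, that $\Gamma\in C^1(\I)$, and that $(y_\mu,m_\mu)$ is $C^1$ in $(r,\mu)\in(0,\infty)\times\I$. Outside the star $y_\mu=M/r-M/R$, so
\begin{equation}\label{Vy}
V[\rho_\mu]+y_\mu=-\kappa(\mu)\quad\text{on }\R^3 .
\end{equation}
The derivatives $(w,q)=\partial_\mu(y_\mu,m_\mu)$ satisfy
\begin{equation}\label{wq}
w'=-\frac q{r^2},\qquad q'=4\pi r^2F'(y_\mu)w,\qquad w(0)=h'(\mu)>0,\quad q(0)=0
\end{equation}
on $(0,R)$. The coefficient $F'(y_\mu)=\rho_\mu'/y_\mu'$ is integrable up to $r=R$. Therefore $(w,q)\neq0$ on $[0,R]$.

For $0<s<h(\nu)$, let $\Gamma_s(\nu)=(r,m_\nu(r))$, where $y_\nu(r)=s$. Put $\Gamma_s(\nu)=0$ for $s\ge h(\nu)$, and $\Gamma_0=\Gamma$. By uniqueness for \eqref{yode}, $\Gamma_s(\nu)=\Gamma_s(\mu)\neq0$ implies $\nu=\mu$. Writing $(r,m)=\Gamma_s(\mu)$ and differentiating, we get
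\begin{equation}\label{tangent}
\partial_\mu\Gamma_s(\mu)=\Big(\frac{r^2}{m}w,\ q+\frac{4\pi r^4F(s)}{m}w\Big)\ne0,\qquad0\le s<h(\mu).
\end{equation}
In particular $\Gamma$ is injective, $R'=R^2w(R)/M$ and $M'=q(R)$.

\subsection{Linearized Euler-Poisson equation}\label{s:lin}

Fix $\mu\in\I$. Write $S=\{|x|<R\}$, and $F'$ for $F'(y_\mu)=1/\Phi''(\rho_\mu)$. Let $X=L^2(S,dx/F')$ and $Y=L^2(S,\rho_\mu dx)^3$, with elements extended by zero. The linearized system is
\[
\sigma_t=-\nabla\cdot(\rho_\mu v),\qquad v_t=-\nabla L\sigma,\qquad L\sigma=\sigma/F'+V[\sigma],
\]
and $\langle L\sigma,\sigma\rangle=\|\sigma\|_X^2-\|\sigma\|_*^2$.

\begin{lemma}\label{L:embed}
The space $X$ embeds continuously in $L^1$ and compactly in $\dot H^{-1}$.
\end{lemma}

\begin{proof}
The first claim follows from $\int_SF'<\infty$. For the second, by duality, we show that $\dot H^1\to L^2(S,F'dx)$ is compact. Let $\varphi^*(\omega)=\sup_{R/2<r<2R}|\varphi(r\omega)|$ for $\omega\in\mathbb S^2$. The Sobolev inequality on each ray gives
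\begin{equation}\label{trace}
\|\varphi^*\|_{L^2(\mathbb S^2)}\le C\|\varphi\|_{H^1(|x|<2R)} .
\end{equation}
Since $y_\mu'(R)\ne0$, we get $\int_{0<y_\mu<\eta}F'\varphi^2\le CF(\eta)\|\nabla\varphi\|_{2}^2$ for small $\eta$. On $\{y_\mu\ge\eta\}$ the weight is bounded and Rellich's theorem applies.
\end{proof}

Let $\sigma_v=-\nabla\cdot(\rho_\mu v)$, taken in $\mathcal D'(\R^3)$, and let $Z=\{v\in Y:\sigma_v\in X\}$. Since $\|\sigma_v\|_*\le C\|v\|_Y$, the form $\langle L\sigma_v,\sigma_v\rangle$ on $Z$ is closed and bounded below in $Y$. It defines a self-adjoint operator $\mathcal A$, and the linearized system gives $v_{tt}+\mathcal Av=0$.

We define $n^u(\mu)$ as the dimension of the negative spectral subspace of $\mathcal A$. An eigenvalue $-\lambda^2<0$ gives a mode growing like $e^{\lambda t}$. Under \eqref{LZhyp}, $\mathcal A$ is the operator $B'LBA$ of \cite{LZ}, and $n^u$ is the index studied there.

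\subsection{Stability for non-radial perturbations}

The next lemma is the Antonov-Lebovitz theorem. We check that the usual proof, as in \cite{LZ}, needs only \eqref{P1}.

\begin{lemma}\label{L:nonrad}
If $\sigma\in X$ has zero mean on spheres, then $\langle L\sigma,\sigma\rangle\ge0$. The inequality is strict if also $\sigma\neq0$ and $\int x\sigma\,dx=0$.
\end{lemma}

\begin{proof}
With $\psi=V[\sigma]$ we have $\int\sigma\psi=-\|\sigma\|_*^2$, so
\[
\langle L\sigma,\sigma\rangle=\|\sigma+F'\psi\|_X^2+\frac1{4\pi}\int\big(|\nabla\psi|^2-4\pi F'1_S\psi^2\big)dx .
\]
Expand $\psi$ in spherical harmonics. Only degrees $l\ge1$ occur. The function $f_0=m_\mu/r^2$ is positive and solves $f_0''+2f_0'/r-2f_0/r^2=-4\pi F'1_Sf_0$. Hence a component $f(r)$ of degree $l$ contributes to the last integral at least
\[
\int_0^\infty\Big(f_0^2\,\big|(f/f_0)'\big|^2+\frac{l(l+1)-2}{r^2}f^2\Big)r^2dr .
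\]
This is an identity for $f\in C_c^\infty(0,\infty)$, and the inequality follows by density and Fatou's lemma. Thus $\langle L\sigma,\sigma\rangle\ge0$. Equality forces $\psi=-a\cdot\nabla y_\mu$ and $\sigma=a\cdot\nabla\rho_\mu$ for some $a\in\R^3$. Then $\int x\sigma=-Ma$.
\end{proof}

\subsection{Turning point principle for radial perturbations}

We identify a radial vector field $\xi(r)x/r$ with the function $\xi$, so that $\dv\xi=\xi'+2\xi/r$. Let $X_0$ be the space of radial $\sigma\in X$ with $\int\sigma=0$.

For $\sigma\in X_0$ put $q_\sigma(r)=\int_{|x|<r}\sigma=-\int_{|x|>r}\sigma$. By Cauchy-Schwarz, $q_\sigma^2\le C\|\sigma\|_X^2\min\{r^3,\rho_\mu(r)\}$. So $\xi=-q_\sigma/(4\pi r^2\rho_\mu)$ satisfies $\sigma_\xi=\sigma$ and
\begin{equation}\label{xibound}
|\xi(r)|\le C\|\sigma\|_X\,(r\rho_\mu(r))^{-1/2}.
\end{equation}
Therefore $\xi\mapsto\sigma_\xi$ is an isomorphism from the radial part of $Z$ onto $X_0$. By \eqref{xibound} and dominated convergence, the radial part of $Z$ embeds compactly in $Y$. Hence the radial spectrum of $\mathcal A$ is discrete.

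Every $\sigma_v$ with $v\in Z$ has integral zero, and $L$ commutes with averaging over spheres. By Lemma \ref{L:nonrad}, $n^u(\mu)$ is therefore the Morse index of $L$ on $X_0$.

Let $\phi(r)$ be the continuous polar angle of $(w,q)$ with $\phi(0)=0$.

\begin{lemma}\label{L:sturm}
We have $\phi(R)>0$ and $n^u(\mu)=\lceil\phi(R)/\pi\rceil-1$. A radial zero mode of $\mathcal A$ exists if and only if $\phi(R)\in\pi\mathbb Z$. It is then unique up to a factor, and its density perturbation is $F'w$.
\end{lemma}

\begin{proof}
By Lemma \ref{L:embed}, $X_0$ has an orthonormal basis of vectors $\sigma$ such that $\sigma/F'+\tau V[\sigma]$ is constant on $S$, with $\tau=\tau(\sigma)>0$. This basis diagonalizes $L$, and $\langle L\sigma,\sigma\rangle=1-1/\tau$. In terms of $u=\sigma/F'$, the eigenvalue problem is
\[
(r^2u')'=-4\pi\tau r^2F'u,\qquad u\text{ regular at }0,\qquad u'(R)=0 .
\]
For $\tau\ge0$, take the regular solution with $u(0)=1$. Let $\phi(r,\tau)$ be the continuous polar angle of $(u,-r^2u')$ with $\phi(0,\tau)=0$. Then $\phi(R,0)=0$ and $\phi(R,1)=\phi(R)$. The Wronskian identity gives
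\[
\partial_\tau\phi(R,\tau)=\frac{\int_SF'u^2dx}{u(R)^2+R^4u'(R)^2}>0 .
\]
The eigenvalues are simple, and they are the $\tau>0$ with $\phi(R,\tau)\in\pi\mathbb Z$. Counting those with $\tau<1$ and with $\tau=1$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
Fix $\mu\in\I$ and $s_0\in(0,h(\mu))$. On $[0,s_0]\times(0,\mu]$ define a unit vector $\mathbf e(s,\nu)$ as follows. For $\nu=\mu$ it is the direction of $\partial_\mu\Gamma_s(\mu)$. For $s=0$ and $\nu\notin\I$ it is $(-1,0)$. Elsewhere it is the direction of $\Gamma_s(\mu)-\Gamma_s(\nu)\neq0$. Thus $\mathbf e(0,\nu)=\mathbf e_\mu(\nu)$ for $\nu<\mu$.

\emph{Step 1. Continuity.} Continuity at $\nu=\mu$ holds because $\partial_\nu\Gamma_s(\nu)$ is jointly continuous and nonzero. It remains to consider $(s,\nu)\to(0,\nu_1)$ with $\nu_1\notin\I$. Write $\Gamma_s(\nu)=(r,m)$ where it is defined. Since $y_{\nu_1}>0$ everywhere, $r\to\infty$. By \eqref{concave}, $\limsup m/r\le2y_{\nu_1}(r_1)$ for every fixed $r_1$. Letting $r_1\to\infty$ gives $m/r\to0$. Hence $\mathbf e(s,\nu)\to(-1,0)$.

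\emph{Step 2. The side $s=s_0$.} There is $r_1>0$ such that $\partial_\nu y_\nu>0$ and $\partial_\nu m_\nu>0$ on $(0,r_1]$ for all $\nu$ near $\mu$. Choose $s_0$ so close to $h(\mu)$ that this applies to all $\nu\in[F(s_0),\mu]$, and that $y_\nu(r_1)<s_0$ for these $\nu$. By \eqref{tangent}, both components of $\Gamma_{s_0}$ are strictly increasing on $[F(s_0),\mu]$. For smaller $\nu$ they vanish. So $\mathbf e(s_0,\nu)$ lies in the open first quadrant for all $\nu$. Let $\vartheta(s,\nu)$ be the continuous polar angle of $\mathbf e$ with $\vartheta(s_0,\cdot)\in(0,\pi/2)$.

\emph{Step 3. Small $\nu$.} The ratio $m/r$ at $\Gamma_s(\mu)$ has a positive minimum $k$ over $s\in[0,s_0]$. If $\mathbf e(s,\nu)=(1,0)$ and $\nu<\mu$, then $\Gamma_s(\nu)$ has the same mass as $\Gamma_s(\mu)$ and a smaller radius. Its ratio $m/r$ then exceeds $k$. But this ratio is at most $2h(\nu)$, by \eqref{concave} with $r_1=0$. So for small $\nu$ we have $\mathbf e(s,\nu)\neq(1,0)$ for all $s$, and hence $\vartheta(s,\nu)\in(0,2\pi)$. This shows that $\theta(\mu)$ is well defined and equals $\vartheta(0,\mu)$.

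\emph{Step 4. The side $\nu=\mu$.} Multiply the term containing $F(s)$ in \eqref{tangent} by a parameter in $[0,1]$. The resulting vectors never vanish. They lie in the first quadrant at $s=s_0$, and they do not depend on the parameter at $s=0$. Hence $\theta(\mu)$ is the value at $r=R$ of the continuous angle of $(r^2w/m,q)$ that starts in $(0,\pi/2)$. Multiplying the first component by a positive number preserves each quadrant and each half-axis. So $\theta(\mu)$ and $\phi(R)$ lie between the same consecutive multiples of $\pi/2$, or equal the same one. Since $\phi(R(\mu))$ is continuous in $\mu$, so is $\theta$. Now \eqref{count} follows from Lemma \ref{L:sturm}.
\end{proof}

\begin{corollary}\label{C:record}
Assume \eqref{P1} and let $\mu\in\I$.

(i) If $M(\nu)\le M(\mu)$ for all $\nu\in\I\cap(0,\mu)$, then $n^u(\mu)=0$.

(ii) If $\kappa(\nu)\le\kappa(\mu)$ for all $\nu\in\I\cap(0,\mu)$, then $n^u(\mu)=0$ when $M'(\mu)\ge0$, and $n^u(\mu)=1$ when $M'(\mu)<0$.
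\end{corollary}

\begin{proof}
In case (i) the angle of $\mathbf e_\mu$ stays in $[0,\pi]$. In case (ii) it stays in $[\beta,\beta+\pi]$, where $\beta=\arctan\kappa(\mu)\in(0,\pi/2)$.
\end{proof}

Under \eqref{LZhyp}, $\kappa$ is increasing for small $\mu$ (see the proof of Theorem 1.1 in \cite{LZ}). So part (ii) gives the starting value of $n^u$, including for $\gamma_0=4/3$.

\section{Nonlinear stability and instability}

From now on we assume \eqref{P1} and \eqref{P2}, with $\gamma\le2$ without loss of generality. We fix $\mu\in\I$ and let $\nu$ range over a small neighborhood of $\mu$. Constants depend only on $P$, $\mu$ and $c_0$.

Since $|P''|\le C\Phi''$, the limit $P'(0+)$ exists, and it is zero by \eqref{P1}. Together with $\rho\Phi'=P+\Phi$ and $\Phi=\rho\int_0^\rho P(s)s^{-2}ds$, this gives
\begin{equation}\label{struct}
C\Phi\pm P\ \text{ are convex},\qquad P+\rho\Phi'\le C\Phi,\qquad\Phi(\rho)\ge c\rho^\gamma\ \ (\rho\ge1).
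\end{equation}
Moreover $P'$ and $h$ are comparable on bounded sets. Hence, by \eqref{concave},
\begin{equation}\label{vacuum}
c\,(R(\nu)-r)\le P'(\rho_\nu(r))\le C\,(R(\nu)-r),\qquad0\le r\le R(\nu).
\end{equation}

\subsection{The relative energy}

Let $\mathcal E(\nu)=E(\rho_\nu,0)+\kappa(\nu)M(\nu)$. Expanding $\|\rho\|_*^2$ and using \eqref{Vy}, we obtain
\begin{equation}\label{rel}
E(\rho,j)+\kappa(\nu)\int\rho\,dx-\mathcal E(\nu)=d_\nu(\rho,j)-\frac12\|\rho-\rho_\nu\|_*^2 .
\end{equation}
For two stars we have
\[
\|\rho_{\nu'}-\rho_\nu\|_*^2=\int_0^\infty\frac{(m_{\nu'}-m_\nu)^2}{r^2}dr\le C|\nu'-\nu|^2,
\]
and $d_\nu(\rho_{\nu'},0)\le\int(y_{\nu'}-y_\nu)(\rho_{\nu'}-\rho_\nu)=o(|\nu'-\nu|)$. So \eqref{rel} with $(\rho,j)=(\rho_{\nu'},0)$ yields
\begin{equation}\label{Eprime}
\mathcal E'(\nu)=\kappa'(\nu)M(\nu).
\end{equation}
Let $\mathcal H=\dot H^1(\R^3)\oplus\R$, where the second summand consists of the constant functions.

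\begin{lemma}\label{L:coer}
Let $\ell_1,\dots,\ell_n\in\mathcal H$ be such that $\langle L\sigma,\sigma\rangle>0$ for every nonzero $\sigma\in X$ with all $\int\sigma\ell_k=0$. If $|\nu-\mu|$ and $H=d_\nu(\rho,0)$ are small, then
\begin{gather}
\|\rho-\rho_\nu\|_{\mathcal H^*}^2\le CH,\label{coer1}\\
\frac12\|\rho-\rho_\nu\|_*^2\le(1-c)H+C\sum_k\Big(\int(\rho-\rho_\nu)\ell_k\Big)^2.\label{coer2}
\end{gather}
\end{lemma}

\begin{proof}
We argue by contradiction. Take $\nu_n\to\mu$ and $\rho_n$ with $0<\delta_n^2=d_{\nu_n}(\rho_n,0)\to0$. Put $\sigma_n=(\rho_n-\rho_{\nu_n})/\delta_n$ and $y_n=y_{\nu_n}$. We claim that
\begin{equation}\label{claim}
\limsup_n\int\sigma_n\varphi_n\le1+\frac12\int_SF'\varphi^2\qquad\text{whenever }\varphi_n\rightharpoonup\varphi\text{ in }\mathcal H .
\end{equation}
Let $\Pi(y)=\sup_{\rho\ge0}(\rho y-\Phi(\rho))$. Then $\Pi'=F$, and $\Pi(y)\le C(1+y_+)^6$ by \eqref{struct}. Set $\beta(y,t)=\Pi(y+t)-\Pi(y)-F(y)t$ and $t_n=\delta_n\varphi_n$. Young's inequality $\rho(y+t)\le\Phi(\rho)+\Pi(y+t)$ gives
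\[
\int\sigma_n\varphi_n\le1+\delta_n^{-2}\int\beta(y_n,t_n)\,dx .
\]
Fix a small $\eta>0$. We split the last term over four regions.

Where $|t_n|>\eta$, we have $\beta\le C_\eta t_n^6$, and the constant part of $t_n$ is at most $\eta/2$ for large $n$. By Sobolev's inequality this region contributes $O(\delta_n^4)$.

Where $|t_n|\le\eta$ and $y_n<-2\eta$, we have $\beta=0$.

Where $|t_n|\le\eta$ and $|y_n|\le2\eta$, put $\tau(\omega)=\min\{\eta,\delta_n\varphi_n^*(\omega)\}$. Then $\beta\le\tau\,(F(y_n+\tau)-F(y_n-\tau))$, and
\[
\int_{-2\eta}^{2\eta}\big(F(y+\tau)-F(y-\tau)\big)dy\le2\tau F(3\eta).
\]
Here $|y_n'|\ge c$. Integrating along rays and using \eqref{trace}, we see that this region contributes at most $CF(3\eta)$.

Where $|t_n|\le\eta$ and $y_n>2\eta$, we have $\delta_n^{-2}\beta=\varphi_n^2\int_0^1(1-s)F'(y_n+st_n)ds$. The derivative $F'$ is bounded and continuous on this range, and $\varphi_n\to\varphi$ in $L^2_{\rm loc}$. So the upper limit of this contribution is at most $\frac12\int_SF'\varphi^2$. Letting $\eta\to0$ proves \eqref{claim}.

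The claim also holds along every subsequence. Applying it to norming unit vectors shows that $\sigma_n$ is bounded in $\mathcal H^*$, which proves \eqref{coer1}. Applying it to large multiples of $\pm\varphi_n$ shows that $\int\sigma_n\varphi_n\to0$ whenever $\varphi_n\rightharpoonup0$. Hence a subsequence converges strongly in $\mathcal H^*$ to some $\sigma$. By \eqref{claim} and scaling, $\sigma(\varphi)^2\le2\int_SF'\varphi^2$. So $\sigma\in X$ and $\|\sigma\|_X^2\le2$.

If \eqref{coer2} fails for $\rho_n$ with $c=1/n$ and $C=n$, then all $\int\sigma\ell_k=0$ and $\|\sigma\|_*^2\ge2$. Thus $\sigma\ne0$ and $\langle L\sigma,\sigma\rangle\le0$, a contradiction.
\end{proof}

Now consider a dissipative solution with initial energy $E_0$. Its mass $M_0$ is conserved, because $j$ is bounded in $L^1$. Its density is bounded in $L^1\cap L^\gamma$ on bounded time intervals. Test \eqref{EP1} with the mollification of $\varphi\in\dot H^1$ at scale $\varepsilon$. With $\gamma'=\gamma/(\gamma-1)\in[2,6)$, this gives
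\begin{equation}\label{holder}
\|\rho(t)-\rho(s)\|_*\le C\big(|t-s|\varepsilon^{-3/2}+\varepsilon^{3/\gamma'-1/2}\big).
\end{equation}
So $\rho$ is continuous in $\|\cdot\|_*$. Define
\[
G(\nu)=E_0+\kappa(\nu)M_0-\mathcal E(\nu),\qquad\Delta(\nu)=M_0-M(\nu),
\]
\[
D(t;z,\nu)=G(\nu)+\frac12\|\rho(t,\cdot+z)-\rho_\nu\|_*^2 .
\]
The function $D$ is continuous in all its arguments, and $G'=\kappa'\Delta$ by \eqref{Eprime}. By \eqref{rel} and the energy inequality,
\begin{equation}\label{Dbound}
d_\nu\big(\rho(t,\cdot+z),j(t,\cdot+z)\big)+c_0|\mathfrak R(t)|(\R^3)\le D(t;z,\nu)\quad\text{for a.e. }t .
\end{equation}
By lower semicontinuity, $d_\nu\le D$ for every $t$. All bootstrap arguments below are made with $D$, so we never need $d_\nu$ to be continuous in time.

\subsection{Regularity of radial modes}

Let $p_\nu=\rho_\nu P'(\rho_\nu)$ and $g_\nu=4m_\nu/r^3$. For a radial field $\xi$ set
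\[
\mathcal L_\nu\xi=P'(\rho_\nu)\dv\xi+y_\nu'\xi-4\pi\int_r^\infty\rho_\nu\xi\,ds .
\]
The last term equals $V[\nabla\cdot(\rho_\nu\xi)]$, so $\mathcal L_\mu\xi=-L\sigma_\xi$ in $S$. From $y''=-4\pi\rho-2y'/r$ and $P'(\rho)\rho'=\rho y'$ we get Eddington's form
\begin{equation}\label{edd}
(\mathcal L_\nu\xi)'=\rho_\nu^{-1}(p_\nu\dv\xi)'+g_\nu\xi,\qquad0<r<R(\nu).
\end{equation}
For $f\in C[0,R(\nu)]$ define
\[
(T_\nu f)(r)=\frac1{r^2}\int_0^r\frac{s^2}{p_\nu(s)}\int_s^{R(\nu)}\rho_\nu(t)f(t)\,dt\,ds .
\]
Since $\rho_\nu$ is decreasing, \eqref{vacuum} gives $|\dv T_\nu f|\le C\|f\|_\infty$. So $T_\nu$ maps $C[0,R(\nu)]$ boundedly into Lipschitz vector fields. We extend such a field to $\R^3$ by $\xi(r)=\xi(R(\nu))(2-r/R(\nu))_+$ for $r\ge R(\nu)$.

\begin{lemma}\label{L:lip}
If $\xi$ is a radial eigenfunction of $\mathcal A$ with eigenvalue $\omega$, then $\xi=T_\mu((g_\mu+\omega)\xi)$, and $\xi$ is Lipschitz.
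\end{lemma}

\begin{proof}
We omit the index $\mu$. By \eqref{edd}, $(p\dv\xi)'=-\rho(g+\omega)\xi$ on $(0,R)$. By \eqref{xibound} the right side is integrable, so $p\dv\xi$ has limits at both ends. Since $r^2\xi\to0$ at the origin, $\xi=O(r)$ there.

At $r=R$ we use $p\dv\xi=-P'(\rho)\sigma_\xi-\rho y'\xi$ and $\rho\xi\to0$. If the limit of $p\dv\xi$ were nonzero, then $\|\sigma_\xi\|_X^2=\int(P'(\rho)\sigma_\xi)^2/p\,dx$ would diverge, by \eqref{vacuum}. Hence
\[
p\dv\xi=\int_r^R\rho(g+\omega)\xi\,ds .
\]
It remains to bound $\xi$ near $R$. Let $k_\varepsilon=1+\varepsilon\rho^{-1/2}$. By \eqref{xibound}, $N_\varepsilon=\sup_{[r_0,R)}|\xi|/k_\varepsilon$ is finite. As $\rho k_\varepsilon$ decreases in $r$, \eqref{vacuum} gives $|\dv\xi|\le CN_\varepsilon k_\varepsilon$ on $[r_0,R)$. As $k_\varepsilon$ increases, integration gives
\[
N_\varepsilon\le|\xi(r_0)|+C(R-r_0)N_\varepsilon .
\]
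Take $r_0$ close to $R$ and let $\varepsilon\to0$.
\end{proof}

Let $\xi_k$ be an orthogonal basis of radial eigenfunctions for the nonpositive eigenvalues $-\lambda_k^2$ of $\mathcal A$, extended to $\R^3$ as above. Let $\chi_k=-\int_r^\infty\xi_k\,ds$, so that $\nabla\chi_k=\xi_k$.

If $\theta(\mu)<\pi$, there is no such eigenfunction. If $\theta(\mu)=\pi$, there is exactly one, which we take to be
\[
\xi_0=-\frac{q}{4\pi r^2\rho_\mu},\qquad\sigma_{\xi_0}=F'w .
\]
In this case $M'(\mu)=0$ and $R'(\mu)<0$, so $\kappa'(\mu)>0$. The function $L\sigma_{\xi_0}$ is constant in $S$, and $V[\sigma_{\xi_0}]$ vanishes at $r=R$. Therefore
\begin{equation}\label{K0}
\mathcal L_\mu\xi_0=-w(R)=\kappa'(\mu)\quad\text{in }S .
\end{equation}
Also $A(\nu):=\int\rho_\nu\chi_0\,dx=-\int_0^\infty m_\nu\xi_0\,dr$ is $C^1$, and $A'(\mu)=I:=\|\xi_0\|_Y^2>0$.

\begin{lemma}\label{L:family}
Let $\theta(\mu)=\pi$. For $\nu$ near $\mu$ there are uniformly Lipschitz radial fields $\zeta_\nu$ and numbers $\alpha_\nu$ such that
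\[
\zeta_\nu=T_\nu(g_\nu\zeta_\nu+\alpha_\nu\xi_0)\ \text{ on }[0,R(\nu)],\qquad\zeta_\mu=\xi_0,\qquad\alpha_\mu=0 .
\]
The map $\nu\mapsto(\zeta_\nu,\alpha_\nu)\in L^\infty(\R^3)\times\R$ is Lipschitz.
\end{lemma}

\begin{proof}
Use the variable $s=r/R(\nu)\in[0,1]$, and let a hat denote a function of $s$. Then $\partial_\nu\hat m_\nu=O(s^3)$ and
\[
\hat y_\nu(s)=\int_s^1\frac{\hat m_\nu(t)}{R(\nu)t^2}\,dt .
\]
So $\partial_\nu\hat g_\nu$ is bounded and $|\partial_\nu\hat y_\nu|\le C(1-s)$. By \eqref{vacuum}, $\partial_\nu\log\hat\rho_\nu=\partial_\nu\hat y_\nu/P'(\hat\rho_\nu)$ is bounded. By \eqref{P2}, so is $\partial_\nu\log\hat p_\nu$. Hence $T_\nu$ becomes a compact operator on $C[0,1]$ which is Lipschitz in $\nu$ in operator norm. With $\xi_*(s)=\xi_0(R(\mu)s)$, the same Lipschitz dependence holds for
\[
\mathcal K_\nu(\zeta,\alpha)=\Big(\zeta-T_\nu(g_\nu\zeta+\alpha\xi_0),\ \int_0^1\hat\zeta\,\xi_*\,ds\Big)
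\]
on $C[0,1]\times\R$. This operator is a compact perturbation of the identity.

Suppose $\mathcal K_\mu(\zeta,\alpha)=0$. Integration by parts gives $(f_1,T_\mu f_2)_Y=\int_Sp_\mu\dv T_\mu f_1\,\dv T_\mu f_2$, so $T_\mu$ is symmetric in $Y$. Since $\xi_0=T_\mu(g_\mu\xi_0)$,
\[
(g_\mu\xi_0,\zeta)_Y=(\xi_0,g_\mu\zeta+\alpha\xi_0)_Y ,
\]
and thus $\alpha=0$. Now $\zeta$ is Lipschitz, so it lies in $Z$, and $L\sigma_\zeta$ is constant by \eqref{edd}. So $\zeta$ is a zero mode, hence a multiple of $\xi_0$. The second component of $\mathcal K_\mu$ then gives $\zeta=0$.

Therefore $\mathcal K_\nu$ is invertible for $\nu$ near $\mu$. Solve $\mathcal K_\nu(\zeta_\nu,\alpha_\nu)=(0,\int_0^1\xi_*^2)$ and extend $\zeta_\nu$ as above.
\end{proof}

\subsection{Modulation equations}

Let $\eta_i=x_i\eta(|x|)$ for $i=1,2,3$, where $\eta$ is a smooth cutoff equal to $1$ for $|x|\le2R$. Given $z(t)$ and $\nu(t)$, write
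\[
\bar\rho=\rho(t,\cdot+z),\quad\bar j=j(t,\cdot+z),\quad\tilde\rho=\bar\rho-\rho_\nu,\quad a_k=\int\tilde\rho\chi_k,\quad D(t)=D(t;z(t),\nu(t)).
\]
We determine $z$ by the conditions
\begin{equation}\label{orth}
\int\bar\rho\,\eta_i\,dx=0,\qquad i=1,2,3 .
\end{equation}
If $\theta(\mu)\ne\pi$, we take $\nu\equiv\mu$. If $\theta(\mu)=\pi$, we determine $\nu$ by $a_0=0$, that is, by $\int\bar\rho\chi_0=A(\nu)$.

\begin{lemma}\label{L:mod}
Let $d_0=d_\mu(\rho(0),j(0))$ be small. Then $C^1$ functions $z(t),\nu(t)$ as above exist for as long as $D(t)+|\nu(t)-\mu|$ stays below a fixed small constant. Initially $D(0)+|\nu(0)-\mu|^2\le Cd_0$, and $(z(0),\nu(0))=(0,\mu)$ if $\rho(0)=\rho_\mu$. Moreover,
\begin{gather}
cD\le G(\nu)+C\Delta(\nu)^2+C\sum_ka_k^2,\label{key}\\
|\dot z|+|\dot\nu|\le C\sqrt D,\qquad\frac d{dt}\int\bar\rho\chi_k=\int\bar j\cdot\xi_k+O(D),\label{adot}\\
\inf_{z'}\|\bar\rho(\cdot+z')-\rho_\mu\|_*\ge c\|\bar\rho-\rho_\mu\|_* .\label{orbit}
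\end{gather}
\end{lemma}

\begin{proof}
For $\varphi\in C_c^1$, the function $\int\rho(t,x)\varphi(x-z)dx$ is $C^1$ in $(t,z)$. Its time derivative is $\int\bar j\cdot\nabla\varphi$, and $\|j\|_{1}\le C\sqrt D$. The functions $\nabla\eta_i$ and $\xi_k$ belong to $\mathcal H$, and $\int\rho_\nu\xi_k\,dx=0$ by symmetry.

So by \eqref{coer1} and \eqref{Dbound}, the Jacobian of the defining conditions in $(z,\nu)$ is
\[
-\operatorname{diag}\big(M(\nu),M(\nu),M(\nu),A'(\nu)\big)+O(\sqrt D),
\]
where the last entry is omitted if $\nu\equiv\mu$. The implicit function theorem gives $(z(0),\nu(0))=(0,\mu)+O(\sqrt{d_0})$, the continuation in $t$, and \eqref{adot}. Since $G(\mu)\le d_0$, $G'=\kappa'\Delta$ and $|\Delta(\mu)|\le C\sqrt{d_0}$, we get $D(0)\le Cd_0$.

Suppose $\sigma\in X$ is annihilated by $1$, the $\eta_i$ and the $\chi_k$. Its radial part is $\sigma_\xi$ for some $\xi$, and $(\xi,\xi_k)_Y=\int\sigma\chi_k=0$. The spectral theorem and Lemma \ref{L:nonrad} give $\langle L\sigma,\sigma\rangle>0$ unless $\sigma=0$. So Lemma \ref{L:coer} applies with these functions. As $\int\tilde\rho=\Delta(\nu)$, it yields
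\[
D\le G(\nu)+(1-c)D+C\Delta(\nu)^2+C\sum_ka_k^2,
\]
which is \eqref{key}.

Finally, suppose that $a=\|\bar\rho-\rho_\mu(\cdot-z')\|_*\le\|\bar\rho-\rho_\mu\|_*$. The right side is small, so $|z'|<R$. Then \eqref{orth} gives $M|z_i'|=|\int(\rho_\mu(\cdot-z')-\bar\rho)\eta_i|\le Ca$. Hence $\|\bar\rho-\rho_\mu\|_*\le a+C|z'|\le Ca$, which proves \eqref{orbit}.
\end{proof}

The next lemma is the only place where the momentum equation is used.

\begin{lemma}\label{L:virial}
Let $(\zeta_\nu,\alpha_\nu,k)$ be either $(\xi_k,-\lambda_k^2,k)$ with $\nu\equiv\mu$, or the family of Lemma \ref{L:family} with $k=0$. Then $\mathcal L_\nu\zeta_\nu+\alpha_\nu\chi_k$ equals a constant $K_\nu$ on $[0,R(\nu)]$, and $K_\nu$ is continuous in $\nu$. In the setting of Lemma \ref{L:mod}, the function $b(t)=\int\bar j\cdot\zeta_{\nu(t)}\,dx$ is locally Lipschitz, and
\begin{equation}\label{bdot}
\dot b=K_\nu\Delta(\nu)-\alpha_\nu a_k+O(D)\quad\text{for a.e. }t .
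\end{equation}
\end{lemma}

\begin{proof}
In both cases $\zeta_\nu=T_\nu(g_\nu\zeta_\nu+\alpha_\nu\xi_k)$, so $(\mathcal L_\nu\zeta_\nu)'=-\alpha_\nu\xi_k$ by \eqref{edd}. Since $P'(0)=0$, the function $\mathcal L_\nu\zeta_\nu$ is continuous across the surface. Outside the star it equals $y_\nu'\zeta_\nu$. Hence $K_\nu=(y_\nu'\zeta_\nu+\alpha_\nu\chi_k)(R(\nu))$, which is continuous in $\nu$, and
\begin{equation}\label{outside}
|\mathcal L_\nu\zeta_\nu+\alpha_\nu\chi_k-K_\nu|\le C\min\{r-R(\nu),1\}\le C|y_\nu|,\qquad r\ge R(\nu).
\end{equation}

First keep $(z,\nu)$ fixed, and let $\psi=V[\tilde\rho]$. Subtracting the steady equation from the momentum equation gives
\[
\bar j_t+\nabla(P'(\rho_\nu)\tilde\rho)-\tilde\rho\nabla y_\nu+\rho_\nu\nabla\psi=-\nabla\cdot\mathbb S,
\]
\[
\mathbb S=\frac{\bar j\otimes\bar j}{\bar\rho}+\big(P(\bar\rho)-P(\rho_\nu)-P'(\rho_\nu)\tilde\rho\big)\mathrm{Id}+\mathbb T(\psi)+\mathfrak R(t,\cdot+z).
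\]
By \eqref{struct}, the pressure term in $\mathbb S$ is bounded pointwise by $C(\Phi(\bar\rho)-\Phi(\rho_\nu)-\Phi'(\rho_\nu)\tilde\rho)$. So \eqref{coer1} and \eqref{Dbound} give $|\mathbb S|(\R^3)\le CD$.

Test the equation with mollifications of $\zeta_\nu$, whose gradients are uniformly bounded. The terms $P'(\rho_\nu)\tilde\rho$, $\tilde\rho\nabla y_\nu$ and $\rho_\nu\nabla\psi$ are integrable, so we may pass to the limit in them. Since $-\int\rho_\nu\zeta_\nu\cdot\nabla\psi=\int\tilde\rho\,V[\nabla\cdot(\rho_\nu\zeta_\nu)]$, the result is
\[
\frac d{dt}\int\bar j\cdot\zeta_\nu=\int\tilde\rho\,\mathcal L_\nu\zeta_\nu+O(D)=K_\nu\Delta(\nu)-\alpha_\nu a_k+O(D).
\]
In the last step we used \eqref{outside} and $\int_{r>R(\nu)}\bar\rho|y_\nu|\le D$.

Now let $(z,\nu)$ move. To estimate $b(t')-b(t)$, apply the last formula on $[t,t']$ with the parameters frozen at time $t$. Changing them to their values at $t'$ costs at most
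\[
C\|j(t')\|_1\big(|z(t')-z(t)|+|\nu(t')-\nu(t)|\big).
\]
Divide by $t'-t$, and use \eqref{adot} and the continuity of $D(t;z,\nu)$. This gives \eqref{bdot}.
\end{proof}

\subsection{Spectrally stable and unstable stars}

\begin{proof}[Proof of Theorem \ref{T2} (i)]
Here $\nu\equiv\mu$ and there is no $a_k$. Since $G(\mu)\le d_0$ and $\Delta(\mu)^2\le Cd_0$, \eqref{key} gives $D(t)\le Cd_0$ for as long as $D$ is small. By continuity this bound holds for all $t$, and $d^{\rm orb}\le D$.

In particular $\|\rho(t)\|_*\le\|\rho_\mu\|_*+C\sqrt{d_0}$. So the solution given by Proposition \ref{P:exist} with $\Lambda=\|\rho_\mu\|_*+1$ is global.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2} (ii)]
Again $\nu\equiv\mu$. Normalize the $\xi_k$ in $Y$, and let $\lambda_1=\lambda$ be the largest $\lambda_k$. A zero eigenvalue, if there is one, is included among the $-\lambda_k^2$. Take the data $(\rho_\mu,\delta\rho_\mu\xi_1)$. Then $G(\mu)=\delta^2/2$ and $\Delta(\mu)=0$. With $b_k=\int\bar j\cdot\xi_k$, relations \eqref{key}, \eqref{adot} and \eqref{bdot} read
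\begin{equation}\label{system}
\dot a_k=b_k+O(D),\qquad\dot b_k=\lambda_k^2a_k+O(D),\qquad D\le C\Big(\delta^2+\sum_ka_k^2\Big).
\end{equation}
The vector $U=(a_k,b_k)_k$ vanishes at $t=0$ except for $b_1(0)=\delta$. The flow of the linear part has norm at most $Ce^{\lambda t}$. If $U_{\rm lin}$ is the linear solution with the same data, then
\[
|U(t)-U_{\rm lin}(t)|\le C\int_0^te^{\lambda(t-s)}\big(\delta^2+|U(s)|^2\big)ds .
\]
Fix a small $\epsilon_1>0$ and let $T_\delta=\lambda^{-1}\log(\epsilon_1/\delta)$. A continuity argument on $[0,T_\delta]$ gives
\[
|U(t)|^2+D(t)\le C\delta^2e^{2\lambda t},\qquad a_1(t)=\frac\delta\lambda\sinh\lambda t+O(\delta^2e^{2\lambda t}),
\]
with constants independent of $\epsilon_1$. In particular $D$ stays small. At time $T_\delta$ we get $\|\bar\rho-\rho_\mu\|_*\ge c\,a_1\ge c\epsilon_1$, and \eqref{orbit} finishes the proof.
\end{proof}

\begin{remark}
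With $\nu\equiv\mu$ in place of the condition $a_0=0$, the derivation of \eqref{system} is valid for every $\mu\in\I$. For $\delta=0$, Gronwall's inequality then gives $D\equiv0$ and $\dot z\equiv0$. So the static star is the only dissipative solution with its own data. The instabilities proved here do not come from non-uniqueness at the star.
\end{remark}

\subsection{The turning point}

Let $\theta(\mu)=\pi$. Now $\nu(t)$ is chosen so that $a_0=0$. Put $N(\nu)=M(\nu)-M(\mu)$. Then $W'=\kappa'N$, with $\kappa'\ge c$ near $\mu$, and
\begin{equation}\label{GW}
G(\nu)=G(\mu)+(\kappa(\nu)-\kappa(\mu))\Delta(\mu)-W(\nu),\qquad\Delta(\nu)=\Delta(\mu)-N(\nu).
\end{equation}

\begin{proof}[Proof of Theorem \ref{T2} (iii)(a)]
By \eqref{key} and \eqref{GW}, there is a constant $C_1$ such that
\begin{equation}\label{barrier}
0\le cD\le-W(\nu)+C_1N(\nu)^2+C\sqrt{d_0}.
\end{equation}
We claim that $W>C_1N^2$ at points $\nu_-<\mu<\nu_+$ arbitrarily close to $\mu$. Suppose instead that $W\le C_1N^2\le C_2(W')^2$ on $[\mu,\mu+\epsilon]$ for all small $\epsilon$. Pick $\nu_1\in(\mu,\mu+\epsilon/2)$ with $W(\nu_1)>0$, and consider the component of $\{W>0\}$ containing it. There $W'$ does not vanish, and $W=0$ at the left end, so $W'>0$. The component therefore reaches $\mu+\epsilon$, and on it $(\sqrt W)'\ge(4C_2)^{-1/2}$. This gives $W(\mu+\epsilon)\ge\epsilon^2/(16C_2)$. But $W(\mu+\epsilon)=o(\epsilon^2)$, because $M'(\mu)=0$. The left side of $\mu$ is treated in the same way, and the claim follows.

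Fix such $\nu_\pm$. If $d_0$ is small enough, then $\nu(0)\in(\nu_-,\nu_+)$, and \eqref{barrier} prevents $\nu(t)$ from reaching $\nu_\pm$. It also gives
\[
D(t)\le C\max_{[\nu_-,\nu_+]}(|W|+N^2)+C\sqrt{d_0}.
\]
So the modulation continues for all $t$, and
\[
d^{\rm orb}(t)\le D(t;z(t),\mu)\le d_0+C\big(D(t)+|\nu(t)-\mu|^2\big)
\]
is as small as we wish. Global existence follows as in (i).
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2} (iii)(b)]
Assume $M(\nu)\le M(\mu)$ on $[\mu,\mu+\epsilon]$. For a left neighborhood, reverse the signs of $\nu-\mu$, of $b$ and of the initial momentum in what follows.

Take the data $(\rho_\mu,\delta\rho_\mu\xi_0)$. On $[\mu,\mu+\epsilon]$ we have $\Delta=-N\ge0$, and $G=I\delta^2/2+|W|$ is nondecreasing. Since $\Delta$ is nonnegative, Lipschitz and zero at $\mu$,
\[
\Delta(\nu)^2\le C\int_\mu^\nu\Delta\le CG(\nu).
\]
Hence \eqref{key} gives $D\le CG(\nu)$. For small $\epsilon$ and $\delta$, the modulation therefore continues while $\nu\in[\mu,\mu+\epsilon]$.

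Let $b=\int\bar j\cdot\zeta_\nu$. By \eqref{K0}, $K_\nu$ is close to $\kappa'(\mu)>0$. Since $a_0=0$, \eqref{bdot} gives
\begin{equation}\label{b1}
\dot b\ge c_1G'(\nu)-CG(\nu)
\end{equation}
for some $c_1>0$. By \eqref{adot} and Lemma \ref{L:family},
\begin{equation}\label{b2}
A'(\nu)\dot\nu=\int\bar j\cdot\xi_0+O(D)=b+O\big(\epsilon\sqrt{G(\nu)}+G(\nu)\big).
\end{equation}

Let $c_2=I\min\{2,c_1\}$. At $t=0$ we have $\nu=\mu$, $b=I\delta>0$ and $b^2=2IG(\mu)$. Consider the maximal time interval on which $\nu\in[\mu,\mu+\epsilon]$ and $b\ge\frac12\sqrt{c_2G(\nu)}$. For small $\epsilon$ and $\delta$, \eqref{b2} gives $b/(2I)\le\dot\nu\le2b/I$ on this interval. As $G'\ge0$, \eqref{b1} then implies
\[
\frac d{dt}b^2\ge\big(c_1IG'(\nu)-CG(\nu)\big)\dot\nu .
\]
We integrate and use that $G$ is nondecreasing:
\[
b^2\ge2IG(\mu)+c_1I\big(G(\nu)-G(\mu)\big)-C\epsilon G(\nu)\ge(c_2-C\epsilon)G(\nu)\ge\frac{c_2}2G(\nu).
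\]
This improves the assumed lower bound on $b$. Hence $\dot\nu\ge c\sqrt{G(\nu)}$ until $\nu$ reaches $\mu+\epsilon$. This takes a time at most $C\int_\mu^{\mu+\epsilon}(\delta^2+|W|)^{-1/2}d\nu$. At that moment
\[
\|\bar\rho-\rho_\mu\|_*\ge c\int(\bar\rho-\rho_\mu)\chi_0=c\big(A(\mu+\epsilon)-A(\mu)\big)\ge c\epsilon,
\]
and \eqref{orbit} finishes the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C1}]
(i) At an extremum $M'(\mu)=0$, so $\theta(\mu)$ is a positive multiple of $\pi$. If $\theta(\mu)>\pi$, apply Theorem \ref{T2} (ii). If $\theta(\mu)=\pi$, part (iii)(b) applies on the right of a maximum and on the left of a minimum.

(ii) By continuity of $\theta$, only the case $\theta(\mu)=\pi$ needs proof. The function $F$ is analytic near $h(\mu)$. By \eqref{volterra}, $\Gamma_s(\nu)$ is analytic in $\nu$ near $\mu$ for a fixed $s<h(\mu)$ close to $h(\mu)$. The flow of \eqref{yode} from $y=s$ to $y=0$ is analytic in the initial point. So $M$ is analytic near $\mu$.

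For $\nu$ near $\mu$, $\theta(\nu)<\pi$ is equivalent to $M'(\nu)>0$. If this holds for all $\nu\ne\mu$ near $\mu$, then $W>0$ on both sides, and (iii)(a) applies. Otherwise, by analyticity, $M'\le0$ on one side, and (iii)(b) applies.
\end{proof}

\subsection{Examples}

1. \emph{Polytropic stars.} Let $P=K\rho^\gamma$ with any $\gamma>6/5$. Then $\I=(0,\infty)$, and by scaling $M\propto\mu^{(3\gamma-4)/2}$ and $\kappa\propto\mu^{\gamma-1}$. By Corollary \ref{C:record} (ii), $\theta<\pi$, $\theta=\pi$ or $\theta>\pi$ according as $\gamma>4/3$, $\gamma=4/3$ or $\gamma<4/3$. So the star is stable for all $\gamma>4/3$ and unstable for $6/5<\gamma\le4/3$. For $\gamma=4/3$ we have $W\equiv0$ and $T_\delta\le C/\delta$.

\medskip
2. \emph{White dwarf stars.} Here $P'(\rho)=a\rho^{2/3}(1+b\rho^{2/3})^{-1/2}$ with constants $a,b>0$, so \eqref{P2} holds. It is known that $\I=(0,\infty)$ and $M'>0$; see \cite[Section 3.6]{LZ}. By Corollary \ref{C:record} (i), $\theta<\pi$. Thus all data near a white dwarf, symmetric or not, have global dissipative solutions, and all these solutions stay near its translates.

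\medskip
3. \emph{The first mass maximum.} Assume \eqref{P1} and \eqref{P2}. Suppose that $(0,\mu_0]\subset\I$, that $M$ is strictly increasing there, and that $\mu_0$ is a local maximum of $M$. By Corollary \ref{C:record} (i), all stars with $\mu\le\mu_0$ are spectrally stable. By Theorem \ref{T2}, those with $\mu<\mu_0$ are nonlinearly stable, even where $M'$ vanishes. The star $\rho_{\mu_0}$ is unstable. If the maximum is nondegenerate, then $|W(\nu)|$ is comparable to $|\nu-\mu_0|^3$, and $T_\delta\le C\delta^{-1/3}$.

\section{Appendix: Existence of dissipative solutions}

\begin{proposition}\label{P:exist}
Assume \eqref{P1} and \eqref{P2}, and let $c_0$ be small enough, depending only on $P$. Let $(\rho_0,j_0)$ have finite energy, and let $\Lambda>\|\rho_0\|_*$. Then there is a dissipative solution with these data, either on $[0,\infty)$, or on an interval $[0,T]$ with $\|\rho(T)\|_*=\Lambda$.
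\end{proposition}

\begin{proof}
Let $\mathcal V_N\subset C_c^\infty(\R^3;\R^3)$ be increasing finite dimensional spaces. We choose them so that every field in $C_c^\infty$ is a $C^1$ limit of fields in their union. We look for $u(t)\in\mathcal V_N$, with flow $\mathcal X_t$ and density $\rho(t)=(\mathcal X_t)_\#\rho_0$, such that for all $\varphi\in\mathcal V_N$
\begin{equation}\label{gal}
\frac d{dt}\int\Big(\rho+\frac1N\Big)u\cdot\varphi=\int\big(\rho u\otimes u+P(\rho)\mathrm{Id}+\mathbb T(V[\rho])\big):\nabla\varphi,
\end{equation}
and $\int(\rho_0+1/N)u(0)\cdot\varphi=\int j_0\cdot\varphi$. Taking $\varphi=u(0)$ in the last relation shows that $\int(\rho_0+1/N)|u(0)|^2\le\int|j_0|^2/\rho_0$.

\emph{Step 1. The approximate solutions.} We have $\rho\circ\mathcal X_t=\rho_0/\det D\mathcal X_t$ and
\[
\int\mathbb T(V[\rho]):\nabla\varphi=-\frac12\iint\rho(x)\rho(x')\frac{(x-x')\cdot(\varphi(x)-\varphi(x'))}{|x-x'|^3}\,dx\,dx' .
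\]
By \eqref{struct}, $P\le C\Phi$ and $\Phi(2\rho)\le C\Phi(\rho)$. Changing variables by the bi-Lipschitz map $\mathcal X_t$, we see that all integrals in \eqref{gal} are finite and depend continuously on $u\in C([0,t];\mathcal V_N)$. The matrix multiplying $\dot u$ is at least $1/N$. So Schauder's theorem gives a local solution.

The same formulas give
\[
\frac d{dt}\int\Phi(\rho)=-\int P(\rho)\nabla\cdot u,\qquad\frac d{dt}\frac12\|\rho\|_*^2=\int\mathbb T(V[\rho]):\nabla u .
\]
Taking $\varphi=u(t)$, we find that $E(\rho,\rho u)+\frac1{2N}\|u\|_2^2$ is constant, and hence at most $E(\rho_0,j_0)$. The solution $(\rho_N,u_N)$ therefore exists up to the first time $T_N\le\infty$ at which $\|\rho_N\|_*=\Lambda$. Its mass, kinetic energy, internal energy and $N^{-1}\|u_N\|_2^2$ are bounded uniformly in $N$ and $t$.

\emph{Step 2. Compactness.} Estimate \eqref{holder} holds uniformly in $N$. So along a subsequence $T_N\to T\in(0,\infty]$. If $T_N<\infty$, extend the solution by its final value. The continuity equation gives
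\[
\int_{|x|>2a}\rho_N(t)\le\int_{|x|>a}\rho_0+Ct/a .
\]
Together with the bound in $L^\gamma$, $\gamma>6/5$, this makes $\{\rho_N(t)\}$ precompact in $\dot H^{-1}$. By the Arzel\`a-Ascoli theorem, a subsequence satisfies $\rho_N\to\rho$ in $\|\cdot\|_*$, locally uniformly in $t$. Hence $\mathbb T(V[\rho_N])\to\mathbb T(V[\rho])$ in $L^1$. If $T<\infty$, then $\|\rho(T)\|_*=\Lambda$.

The momenta $j_N=\rho_Nu_N$ are bounded in $L^1\cap L^{2\gamma/(\gamma+1)}$, and $u_N/N\to0$ in $L^2$. By \eqref{gal}, a further subsequence $j_N(t)$ converges weakly for every $t$ to a weakly continuous $j(t)$ with $j(0)=j_0$. By lower semicontinuity, $(\rho,j)$ satisfies the bounds in the definition. It also solves \eqref{EP1}.

\emph{Step 3. The defect.} Pass to weak-$*$ limits, as bounded families of measures, in
\[
\frac{j_N\otimes j_N}{\rho_N}-\frac{j\otimes j}\rho,\qquad P(\rho_N)-P(\rho),\qquad\Phi(\rho_N)-\Phi(\rho).
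\]
Call these limits $\mathfrak K$, $\mathfrak P$ and $\mathfrak F$. Convexity of $(\rho,j)\mapsto(j\cdot e)^2/\rho$ for each $e\in\R^3$ gives $\mathfrak K\ge0$. Convexity of $C\Phi\pm P$ gives $|\mathfrak P|\le C\mathfrak F$. In the limit, \eqref{gal} becomes the momentum equation with $\mathfrak R=\mathfrak K+\mathfrak P\,\mathrm{Id}$. The energy bound becomes
\[
E(\rho(t),j(t))+\Big(\frac12\operatorname{tr}\mathfrak K(t)+\mathfrak F(t)\Big)(\R^3)\le E(\rho_0,j_0)\quad\text{for a.e. }t .
\]
Since $|\mathfrak R|\le C(\operatorname{tr}\mathfrak K+\mathfrak F)$, this is the required inequality when $c_0$ is small.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AFN} A. Abbatiello, E. Feireisl and A. Novotn\'y, Generalized solutions to models of compressible viscous fluids, arXiv:1912.12896.

\bibitem{BTM} J. M. Bardeen, K. S. Thorne and D. W. Meltzer, A catalogue of methods for studying the normal modes of radial pulsation of general-relativistic stellar models, Astrophys. J. 145 (1966), 505--513.

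\bibitem{CCCY} J. A. Carrillo, S. R. Charles, G.-Q. Chen and D. Yuan, Nonlinear stability and instability of finite-energy solutions of the compressible Euler-Riesz equations with general pressure laws, arXiv:2607.26782.

\bibitem{CDGS} J. A. Carrillo, T. D\k{e}biec, P. Gwiazda and A. \'Swierczewska-Gwiazda, Dissipative measure-valued solutions to the Euler-Poisson equation, arXiv:2109.07536.

\bibitem{CCL} M. Cheng, X. Cheng and Z. Lin, Expanding solutions near unstable Lane-Emden stars, arXiv:2305.10218.

\bibitem{CLW} M. Cheng, Z. Lin and Y. Wang, Turning point principle for the stability of viscous gaseous stars, arXiv:2301.07328.

\bibitem{CP} A. Comech and D. Pelinovsky, Purely nonlinear instability of standing waves with minimal energy, Comm. Pure Appl. Math. 56 (2003), 1565--1607.

\bibitem{DLYY} Y. Deng, T.-P. Liu, T. Yang and Z.-A. Yao, Solutions of Euler-Poisson equations for gaseous stars, Arch. Ration. Mech. Anal. 164 (2002), 261--285.

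\bibitem{GS} Y. Guo and W. Strauss, Instability of periodic BGK equilibria, Comm. Pure Appl. Math. 48 (1995), 861--894.

\bibitem{HL} M. Had\v{z}i\'c and Z. Lin, Turning point principle for relativistic stars, arXiv:2006.09749.

\bibitem{Jang} J. Jang, Nonlinear instability theory of Lane-Emden stars, Comm. Pure Appl. Math. 67 (2014), 1418--1465.

\bibitem{Laloy} M. Laloy, On equilibrium instability for conservative and partially dissipative mechanical systems, Internat. J. Non-Linear Mech. 11 (1976), 295--301.

\bibitem{Lam} K. M. Lam, A turning point principle for liquid Lane-Emden stars, arXiv:2607.24530.

\bibitem{LWZ} Z. Lin, Y. Wang and H. Zhu, Nonlinear stability of non-rotating gaseous stars, Math. Ann. 391 (2025), 843--880.

\bibitem{LWZ2} Z. Lin, Y. Wang and H. Zhu, Stability of non-isentropic gaseous stars, arXiv:2609.14250.

\bibitem{LWu} Z. Lin and X. Wu, On the nonlinear instability of nonrotating stars, arXiv:2608.08335.

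\bibitem{LZ} Z. Lin and C. Zeng, Separable Hamiltonian PDEs and turning point principle for stability of gaseous stars, Comm. Pure Appl. Math. 75 (2022), 2511--2572; arXiv:2005.00973.

\bibitem{LS} T. Luo and J. Smoller, Nonlinear dynamical stability of Newtonian rotating and non-rotating white dwarfs and rotating supermassive stars, Comm. Math. Phys. 284 (2008), 425--457.

\bibitem{Maeda} M. Maeda, Stability of bound states of Hamiltonian PDEs in the degenerate cases, arXiv:1107.3629.

\bibitem{NS} K. Nakanishi and W. Schlag, Global dynamics above the ground state energy for the focusing nonlinear Klein-Gordon equation, J. Differential Equations 250 (2011), 2299--2333.

\bibitem{Ohta} M. Ohta, Instability of bound states for abstract nonlinear Schr\"odinger equations, arXiv:1010.1511.

\bibitem{Rein} G. Rein, Non-linear stability of gaseous stars, Arch. Ration. Mech. Anal. 168 (2003), 115--130.

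\end{thebibliography}

\end{document}
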